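\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
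\newcommand{\bR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\ndim}[1]{\operatorname{dim}_\mathrm{nuc}({#1})}

\title[Regularity of essential $^*$-homomorphisms]{Nuclear dimension and the regularity of essential $^*$-homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $^*$-homomorphism into a separable $C^*$-algebra $B$ of finite nuclear dimension is $\cZ$-stable exactly when its image contains no non-zero compact operator in any irreducible representation of $B$. This follows from a stronger result: for such maps, passing from $B$ to $B\otimes\cZ$ induces a bijection on approximate unitary equivalence classes, in both the stable and the unital setting. Nothing is assumed about the ideals or traces of $B$, the domain is any separable $C^*$-algebra, and the UCT is not used. The results apply to the $C^*$-algebras of all countable graphs and to extensions, such as the Cuntz--Toeplitz algebras, that are not themselves $\cZ$-stable.
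\end{abstract}

\maketitle

\section{Introduction}

The nuclear dimension of Winter and Zacharias (\cite{WZ10}) owes much of its importance to what it implies. Winter proved that a unital simple separable non-elementary $C^*$-algebra of finite nuclear dimension absorbs the Jiang--Su algebra $\cZ$ (\cite{JS99, W12}). Through $\cZ$-stability, the dimension bound gives access to the existence and uniqueness theorems for $^*$-homomorphisms on which classification rests (\cite{CGSTW23}).

Outside the simple setting there is an obstruction, since a $\cZ$-stable $C^*$-algebra has no elementary subquotient; that is, it is \emph{nowhere scattered}. Robert and Tikuisis conjectured that this is the only obstruction for separable $C^*$-algebras of finite nuclear dimension (\cite{RT17}). Their conjecture was recently proved in \cite{OAI26}, together with the bound $\ndim{A\otimes\cZ}\leq 1$ for all separable nuclear $A$.

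Many natural algebras of finite nuclear dimension lie outside the scope of that theorem. Finite nuclear dimension passes to extensions (\cite{WZ10}), and Evington, Faurot, and Schafhauser have shown that graph $C^*$-algebras have nuclear dimension at most two (\cite{EFS26}). An extension by the compact operators $\cK$, or the algebra of a finite graph with a source or an isolated cycle, is never $\cZ$-stable. In general, elementary subquotients can even occur densely in the spectrum. This raises the question of how much regularity finite nuclear dimension provides in their presence.

We answer this at the level of morphisms, following the point of view of \cite{G20, BGSW22, G24}. Write $B_\infty=\ell^\infty(B)/c_0(B)$. A $^*$-homomorphism $\phi\colon A\to B$ with separable domain is \emph{$\cZ$-stable} if it extends to a $^*$-homomorphism $A\otimes\cZ\to B_\infty$. For unital maps, this says that $\cZ$ embeds unitally in $B_\infty\cap\phi(A)'$. Borrowing the hypothesis of Voiculescu's theorem (\cite{V76}), call $\phi$ \emph{essential} if
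\begin{equation}
\pi(\phi(A))\cap\cK(H_\pi)=0
\end{equation}
for every irreducible representation $\pi$ of $B$.

\begin{introthm}\label{thm:A}
Let $A$ and $B$ be separable $C^*$-algebras with $\ndim{B}<\infty$. A $^*$-homomorphism $A\to B$ is $\cZ$-stable if and only if it is essential.
\end{introthm}

The identity map of $B$ is essential precisely when $B$ is nowhere scattered, so the absorption theorems of \cite{W12} and \cite{OAI26} are the case $\phi=\id_B$. The dimension hypothesis cannot be weakened to nuclearity, as the identity map of a Villadsen algebra (\cite{V98}) shows.

Theorem~\ref{thm:A} is a consequence of our main result, which says that essential maps cannot distinguish $B$ from $B\otimes\cZ$. Call $\theta\colon A\to B\otimes\cZ$ \emph{essential over $B$} if
\begin{equation}
(\pi\otimes\id_\cZ)(\theta(A))\cap(\cK(H_\pi)\otimes\cZ)=0
\end{equation}
for every irreducible representation $\pi$ of $B$. Approximate unitary equivalence is understood with multiplier unitaries.

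\begin{introthm}[{cf.\ Theorem~\ref{thm:main}}]\label{thm:B}
Let $A$ and $B$ be separable $C^*$-algebras with $\ndim{B}<\infty$. If $B$ is stable, then $\phi\mapsto\phi\otimes1_\cZ$ induces a bijection between the approximate unitary equivalence classes of
\begin{enumerate}
\item essential $^*$-homomorphisms $A\to B$, and
\item $^*$-homomorphisms $A\to B\otimes\cZ$ that are essential over $B$.
\end{enumerate}
If instead $A$ and $B$ are unital, the same holds for unital $^*$-homomorphisms.
\end{introthm}

Thus any existence or uniqueness theorem for maps into $B\otimes\cZ$, up to approximate unitary equivalence, applies to essential maps into $B$. Some restriction on the maps is clearly needed, as one sees by taking $B=\bC$ and $\theta=\id_\cZ$. In two broad situations the restriction is automatic. The first is a condition on the domain, which does not need to be regular in any way.

\begin{introcor}\label{cor:C}
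Let $A$ and $B$ be separable, with $A$ nowhere scattered (e.g.\ simple and non-elementary) and $\ndim{B}<\infty$. Then every $^*$-homomorphism $A\to B$ is $\cZ$-stable. If $A$ is nuclear, every such map has nuclear dimension at most one.
\end{introcor}

The second is a condition on the codomain. Recall that a map is \emph{full} if the image of each non-zero element generates the codomain as an ideal.

\begin{introcor}\label{cor:D}
Let $A$ and $B$ be unital and separable. Suppose $\ndim{B}<\infty$ and $B$ has no finite-dimensional representations.
\begin{enumerate}
\item\label{it:D1} Up to approximate unitary equivalence, the full unital $^*$-homomorphisms $A\to B$ correspond bijectively to those $A\to B\otimes\cZ$. In particular, $\cZ$ embeds unitally into $B$, uniquely up to approximate unitary equivalence.
\item\label{it:D2} If $B$ has no tracial states, then two full unital $^*$-homomorphisms $A\to B$ are approximately unitarily equivalent if and only if they agree in $KL(A,B)$.
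\end{enumerate}
\end{introcor}

Without the dimension hypothesis, unital embeddings of $\cZ$ need not exist (\cite{DHTW09}) and need not be unique (\cite{P26}). We also obtain a $\cZ$-stability criterion for inductive limits with no restriction on dimension growth (Corollary~\ref{cor:limits}). All of these results concern essential maps, so they do not determine the nuclear dimension of a graph algebra or of an extension itself.

\subsection*{Discussion of methods}

If $B$ is $\cZ$-stable, Theorem~\ref{thm:B} is proved by replacing the tensor factor $\cZ$ with a unital copy of $\cZ$ in $B_\infty\cap B'$. In our setting there is no such copy. In Section~\ref{sec:central} we construct two substitutes. One is a central cone over $\cZ$ whose failure to be unital is invisible to the traces that are finite on the image of the given map. This cone carries no information about purely infinite subquotients, so we also need a sequence of orthogonal central elements, each of which is full relative to that image. The construction starts from the covering argument of \cite[Proposition~4.3]{WZ10}. Its colors are combined using commuting copies and a Gaussian sign estimate, a method due to \cite{OAI26}. The new difficulty is that the covering misses a neighborhood of the type~I part of $B$, and this error must be controlled uniformly in the Cuntz semigroup.

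With these in hand, we replace $\cZ$ by a formal difference of matrix algebras. Choose almost multiplicative maps $\cZ\to M_N$ and $\cZ\to M_{N+1}$. Composing them with $\theta\colon A\to B\otimes\cZ$ gives approximate $^*$-homomorphisms
\begin{equation}
\Psi\colon A\to M_N(B)\quad\text{and}\quad\Xi\colon A\to M_{N+1}(B),
\end{equation}
and $\Xi$ is equivalent to $\theta\oplus\Psi$ over $B\otimes\cZ$. The map we want is the complement of an embedding of $\Psi$ in $\Xi$ over $B$. The central cone provides this embedding on all but a negligible part of $\Psi$. The remaining part is absorbed by an ideal-related form of Matui and Sato's property (SI) (\cite{MS12}), based on the excision result in Section~\ref{sec:excision}. Any two ways of absorbing it can be made orthogonal and then rotated into each other, which gives uniqueness. This is carried out in Section~\ref{sec:B}, and the remaining results are deduced in Section~\ref{sec:A}.

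\section{Essential \texorpdfstring{$^*$}{*}-homomorphisms}\label{sec:prelim}

We abbreviate completely positive contractive and unital completely positive to cpc and ucp, and use the structure theory of order zero maps from \cite{WZ09}. Ideals are closed and two-sided unless stated otherwise, $\her(x)$ is the hereditary subalgebra generated by a positive element $x$, and $[x]$ is its Cuntz class. We will often use that $x\leq y$ implies $[x_+]\leq[y]$ when $x$ is self-adjoint and $y$ is positive.

A \emph{sequence algebra} is one of the form $\prod D_n/\bigoplus D_n$. If countably many conditions, each asking that a limit superior vanish, can be met approximately by uniformly bounded elements of a sequence algebra, then they can be met exactly. Each coordinate of the exact solution is taken from one of the approximate solutions. We refer to this as a \emph{diagonal argument}; cf.\ \cite[Lemma~3.1]{KR14}. A map $\eta\colon\bN\to\bN$ tending to infinity induces an endomorphism $\eta^*\colon (x_n)_n\mapsto(x_{\eta(n)})_n$ of $D_\infty$ which fixes $D$.

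\begin{defi}[{\cite[Section~3]{G20}}]
Let $A$ be separable. Two $^*$-homomorphisms $\phi,\psi\colon A\to D$ are \emph{approximately Murray--von Neumann equivalent}, written $\phi\sim\psi$, if there are contractions $u_n\in D$ with $u_n^*\phi(a)u_n\to\psi(a)$ and $u_n\psi(a)u_n^*\to\phi(a)$ for all $a\in A$.
\end{defi}

This relation does not change when $D$ is replaced by $D_\infty$, or by an algebra containing $D$ as a hereditary subalgebra. If $D$ is a sequence algebra, it is implemented exactly by a single contraction $u$, and then
\begin{equation}
\phi(a)u=u\psi(a),\quad uu^*\phi(a)=\phi(a),\quad\text{and}\quad u^*u\psi(a)=\psi(a),\qquad a\in A.
\end{equation}
For unital maps, and for stable $D$, it coincides with approximate unitary equivalence. For these facts, see \cite[Section~3]{G20}. We will use the following intertwining theorem.

\begin{thm}[{\cite[Proposition~3.10 and Theorem~4.3]{G20}}]\label{thm:intertwine}
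Let $A$ be separable, $D$ stable, and $\Phi\colon A\to D_\infty$ a $^*$-homomorphism. If $\eta^*\circ\Phi\sim\Phi$ for every $\eta\colon\bN\to\bN$ tending to infinity, then $\Phi\sim\phi$ for some $^*$-homomorphism $\phi\colon A\to D$.
\end{thm}

For a lower semicontinuous trace $\tau\colon D_+\to[0,\infty]$, let $d_\tau(x)=\lim_n\tau(x^{1/n})$. The next result is Robert's comparison theorem (\cite{R11}), or R{\o}rdam's (\cite{R04}) in the $\cZ$-stable case. It is stated in terms of traces, using that the functionals on the Cuntz semigroup of an exact $C^*$-algebra are the $d_\tau$ (\cite[Section~4]{ERS11}).

\begin{thm}\label{thm:comparison}
Let $\ndim{B}\leq d$, and let $D$ be $B\otimes\cK$ or $B\otimes\cK\otimes\cZ$. Suppose $x,w_0,\dots,w_d\in D_+$ and $\gamma<1$ satisfy $d_\tau(x)\leq\gamma d_\tau(w_j)$ for all $j$ and all lower semicontinuous traces $\tau$. Then $[x]\leq[w_0]+\dots+[w_d]$.
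\end{thm}

We now express essentiality in terms of ideals. Every ideal of $B\otimes\cK\otimes\cZ$ has the form $I\otimes\cK\otimes\cZ$ for a unique ideal $I$ of $B$. We write $\|x+I\|$ for the norm of $x$ modulo this ideal, and use the same notation for other tensor products with $B$. Given $\theta\colon A\to B\otimes\cK\otimes\cZ$ and $a\in A_+$, let $I_\theta(a)$ be the ideal of $B$ corresponding to the ideal generated by $\theta(a)$. It depends only on the $\sim$-class of $\theta$. For brevity, we call $\theta$ essential if it is essential over $B\otimes\cK$. Note that $\phi\colon A\to B\otimes\cK$ is essential if and only if $\phi\otimes1_\cZ$ is.

\begin{lem}\label{lem:typeI}
Let $B$ be separable. A $^*$-homomorphism $\theta\colon A\to B\otimes\cK\otimes\cZ$ is essential if and only if none of the ideals $I_\theta(a)$, $a\in A_+$, has a non-zero type~I quotient.
\end{lem}

\begin{proof}
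If $\theta$ is not essential, then $\pi(I_\theta(a))=\cK(H_\pi)$ for some $a\in A_+$ and some irreducible representation $\pi$ of $B$.

Conversely, suppose $I_\theta(a)/J$ is non-zero and type~I, and set $\gamma=\|\theta(a)+J\|>0$. By Zorn's lemma, there is an ideal $P\supseteq J$ of $B$ which is maximal subject to $\|\theta(a)+P\|=\gamma$. The norm modulo $J_1\cap J_2$ is the larger of the norms modulo $J_1$ and $J_2$, so $P$ is prime. As $B$ is separable, $P=\ker\pi$ for an irreducible representation $\pi$. Now $\pi(I_\theta(a))$ is non-zero, irreducible, and type~I, so it contains $\cK(H_\pi)$. By maximality, the norm $\gamma'$ of $\theta(a)$ modulo $\pi^{-1}(\cK(H_\pi))$ is less than $\gamma$. The image of $\theta((a-\gamma')_+)$ under $\pi\otimes\id$ is then a non-zero element of $\cK(H_\pi)\otimes\cK\otimes\cZ$.
\end{proof}

\begin{defi}\label{def:thick}
An ideal $I$ of $B$ is \emph{thick} if it has an approximate unit $(u_m)_{m=1}^\infty$ of positive contractions such that, for all $m$,
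\begin{enumerate}
\item $u_{m+1}u_m=u_m$, and
\item in every quotient of $B$ in which $u_m$ is non-zero, the ideal generated by $u_{m+1}$ is not type~I.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:thick}
If $B$ is separable and $\theta\colon A\to B\otimes\cK\otimes\cZ$ is essential, then $I_\theta(a)$ is thick for every $a\in A_+$.
\end{lem}

\begin{proof}
Choose an approximate unit of positive contractions for $I_\theta(a)$ with $u_{m+1}u_m=u_m$. Each $u_m$ is in the Pedersen ideal, and so lies in $I_\theta((a-\delta)_+)$ for some $\delta>0$. Likewise, $\theta((a-\delta)_+)$ is in the Pedersen ideal of $I_\theta(a)\otimes\cK\otimes\cZ$, so $I_\theta((a-\delta)_+)$ is contained in the ideal generated by some $u_{m'}$. Pass to a subsequence and apply Lemma~\ref{lem:typeI} to the ideals $I_\theta((a-\delta)_+)$.
\end{proof}

\section{Central sequences away from the compact operators}\label{sec:central}

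Throughout this section, $B$ is unital and separable with $\ndim{B}\leq d<\infty$, and $F=B_\infty\cap B'$. We fix a countable family $\cI$ of thick ideals of $B$. Each $I\in\cI$ is equipped with an approximate unit $(u_m)$ as in Definition~\ref{def:thick}, whose dependence on $I$ we suppress.

For $I\in\cI$, $m\in\bN$, and $b\in B_+$, let $\nu_{I,m}(b)$ be the supremum of $\tau(u_mbu_m)$ over all positive traces $\tau$ of norm at most one on $\her(u_{m+1})$. Thus, for a lower semicontinuous trace $\tau$ on $B$ with $d_\tau(u_{m+1})<\infty$,
\begin{equation}\label{eq:nu}
\tau(u_mbu_m)\leq\nu_{I,m}(b)\,d_\tau(u_{m+1}).
\end{equation}
Define
\begin{equation}
\cN=\{(x_k)_k\in F:\lim_{k}\nu_{I,m}(x_k^*x_k)=0\text{ for all }I\in\cI,\ m\in\bN\}.
\end{equation}
Given a free ultrafilter $\omega$ and positive traces $\tau_k$ of norm at most one on $\her(u_{m+1})$, the functional $x\mapsto\lim_\omega\tau_k(u_mx_ku_m)$ is a trace on $F$. Indeed, $u_mx^*xu_m=y^*y$ and $u_mxx^*u_m=yy^*$ for $y=u_m^{1/2}xu_m^{1/2}$. We call these the \emph{limit traces}. The intersection of their trace-kernel ideals is $\cN$, so $\cN$ is an ideal of $F$.

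\begin{defi}
An element $f\in F_+$ is \emph{large} if its image is full in $F/\cN$ and, for each $I\in\cI$, the ideal of $B_\infty$ generated by $fI$ contains $I$.
\end{defi}

Let $\cC=\{g\in C([0,1],\cZ):g(0)\in\bC1\}$ be the unitized cone over $\cZ$; it contains $C[0,1]$ as its center. The goal of this section is the following theorem.

\begin{thm}\label{thm:central}
There are a unital $^*$-homomorphism $\kappa\colon\cC\to F$ and pairwise orthogonal large elements $f_1,f_2,\ldots\in F\cap\kappa(\cC)'$ such that $\kappa(g)\in\cN$ for all $g\in C[0,1]$ with $g(1)=0$.
\end{thm}

We begin with a variation of \cite[Proposition~4.3]{WZ10} which keeps track of what is left uncovered. Set $r=4(d+1)^2$.

\begin{lem}\label{lem:cover}
Let $\cG\subseteq B$ be finite and $\delta>0$. There is a decreasing sequence $(v_k)$ in $B_+$, whose infimum lies in the type~I summand of $B^{**}$, with the following property. For every $k$, there are contractions $n_1,\dots,n_r\in B$ with $\|n_i^2\|<\delta$ and $\|[n_i,b]\|<\delta$ for $b\in\cG$, such that
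\begin{equation}\label{eq:cover}
2(d+1)\sum_{i=1}^r(n_i^*n_i+n_in_i^*)+v_k\geq1.
\end{equation}
\end{lem}

\begin{proof}
We may assume $\cG$ consists of self-adjoint contractions. Let $\epsilon>0$; constants in $O(\epsilon)$ will depend only on $d$. By \cite[Proposition~4.2]{W12}, for $c=0,\dots,d$ there are finite-dimensional algebras $G^c$, cpc maps $\psi^c\colon B\to G^c$, and cpc order zero maps $\phi^c\colon G^c\to B$ such that the elements $h_c=\phi^c(\psi^c(1))$ satisfy
\begin{equation}\label{eq:colors}
\Big\|1-\sum_ch_c\Big\|<\epsilon\quad\text{and}\quad\|h_cb-\phi^c(\psi^c(b))\|<\epsilon,\qquad b\in\cG.
\end{equation}
Write $\phi^c=t_c\pi_c$, where $t_c=\phi^c(1)$ and $\pi_c\colon G^c\to B^{**}$ is the supporting $^*$-homomorphism. Choose a partition of unity $g_0,g_1,\dots,g_L$ on $[0,1]$, supported in intervals of length $\epsilon$, with $g_0(0)=1$ and $g_lg_{l'}=0$ for $|l-l'|\geq2$. For $\sigma\in\{0,1\}$, let
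\begin{equation}
H_{c,\sigma}=\bigoplus_l\big(\her(g_l(t_c))\cap\pi_c(G^c)'\big)\quad\text{and}\quad b_{c,\sigma}=\sum_lg_l(t_c)\in H_{c,\sigma},
\end{equation}
where $l$ runs over the indices $l\geq1$ of parity $\sigma$. On each summand, $t_c$ is within $\epsilon/2$ of a scalar. Hence
\begin{equation}\label{eq:corner-commute}
\|[z,\phi^c(x)]\|\leq\epsilon\|z\|\|x\|,\qquad z\in H_{c,\sigma},\ x\in G^c.
\end{equation}

Fix $H=H_{c,\sigma}$. It is a finite direct sum of copies of hereditary subalgebras $H_0=\her(g_l(\phi^c(e_{11})))$ of $B$, one for each $l$ and each simple summand of $G^c$, embedded by $z\mapsto\sum_j\pi_c(e_{j1})z\pi_c(e_{1j})$. Let $H'$ be the ideal of $H$ generated by the commutators, and let $(q_k^{c,\sigma})_k$ be an increasing approximate unit for $H'$. The central projection of $H_0^{**}$ corresponding to the abelianization of $H_0$ is an abelian projection of $B^{**}$. It follows that $1_{H^{**}}-q_k^{c,\sigma}$ decreases to a finite sum of abelian projections. Therefore
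\begin{equation}
v_k=2(d+1)\sum_{c,\sigma}h_cb_{c,\sigma}^{1/2}(1-q_k^{c,\sigma})b_{c,\sigma}^{1/2}h_c
\end{equation}
decreases to an element of the type~I summand of $B^{**}$.

Now fix $k$. The algebra $H'$ has nuclear dimension at most $d$ and no characters. So its nuclear dimension approximations can be chosen without one-dimensional summands (\cite[Proposition~3.4]{WZ10}). Indeed, the downward maps can be taken asymptotically order zero (\cite[Proposition~3.2]{WZ10}), and their scalar components then tend to zero. A finite-dimensional algebra without one-dimensional summands contains square-zero partial isometries $s_1,s_2$ with $\sum_i(s_i^*s_i+s_is_i^*)\geq1$. Apply to these the square roots of the $d+1$ order zero maps in an approximation of $b_{c,\sigma}^{1/2}q_k^{c,\sigma}b_{c,\sigma}^{1/2}$. This gives $2(d+1)$ square-zero contractions $z\in H'$ with
\begin{equation}
\sum_z(z^*z+zz^*)\geq b_{c,\sigma}^{1/2}q_k^{c,\sigma}b_{c,\sigma}^{1/2}-\epsilon.
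\end{equation}

Let the $n_i$ be the elements $h_cz$, over all $c$, $\sigma$, and $z$. By \eqref{eq:corner-commute}, $\|n_i^2\|\leq\epsilon$. For $b\in\cG$, \eqref{eq:colors} and \eqref{eq:corner-commute} give, up to $O(\epsilon)$,
\begin{equation}
h_czb\approx z\phi^c(\psi^c(b))\approx\phi^c(\psi^c(b))z\approx bh_cz.
\end{equation}
Finally, $\|h_cg_0(t_c)\|\leq\epsilon$, so the left side of \eqref{eq:cover} is at least
\begin{equation}
2(d+1)\sum_ch_c^2-O(\epsilon)\geq2\Big(\sum_ch_c\Big)^2-O(\epsilon)\geq2-O(\epsilon).
\end{equation}
Taking $\epsilon$ small completes the proof.
\end{proof}

Thickness makes the error terms $v_k$ harmless. It is important that the constant in \eqref{eq:uniform} below does not depend on the sequences.

\begin{lem}\label{lem:error}
Let $(v_k)$ be a decreasing sequence in $B_+$ whose infimum lies in the type~I summand of $B^{**}$, and let $(a_k)$ be a bounded sequence in $B_+$ with $a_k+v_k\geq1$. Let $I\in\cI$ and $m\in\bN$. Then $\nu_{I,m}(v_k)\to0$, and for all large $k$,
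\begin{equation}\label{eq:uniform}
[u_m]\leq3(d+1)\big[(u_{m+5}a_ku_{m+5}-\tfrac34)_+\big].
\end{equation}
\end{lem}

\begin{proof}
Every finite-dimensional representation of $\her(u_{m+1})$ kills $u_m$. Otherwise there would be an irreducible representation of $B$ in which $u_m$ is non-zero and $u_{m+1}$ has finite rank, contrary to thickness. So $u_m$ vanishes in the finite type~I summand of $\her(u_{m+1})^{**}$. A bounded trace $\tau$ on $\her(u_{m+1})$ is supported on a finite summand of the bidual, and so $\tau(u_mv_ku_m)$ decreases to zero. Dini's theorem gives $\nu_{I,m}(v_k)\to0$.

Put $x=u_{m+5}$ and $w_k=(xa_kx-\frac34)_+$, and let $a,v,w\in B_\infty$ be given by the corresponding sequences. We claim that $u_{m+3}$ lies in the ideal of $B_\infty$ generated by $w$. If not, let $\pi$ be the quotient map by this ideal. By thickness, $\pi(u_{m+4})$ generates an ideal of $\pi(B)$ which is not type~I. By Glimm's theorem (\cite{Gl61}), $\pi(B)$ has a factor representation of type II or III in which $u_{m+4}$ is non-zero. A unit vector in the range of $u_{m+4}$ gives a state $\omega$ on $\pi(B)$ with $\omega(\pi(x))=1$ and $\omega(\pi(v_k))\to0$. Extend $\omega$ to a state on $\pi(B_\infty)$. Since $v\leq v_k$ in $B_\infty$ for every $k$, we have $\omega(\pi(v))=0$. Hence $\omega(\pi(xax))=\omega(\pi(a))\geq1$, which contradicts $\pi(w)=0$.

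By the claim, there is $K\in\bN$ with $[u_{m+2}]\leq K[w_k]$ for all large $k$. Put $y=u_{m+1}$. We have $y^2\leq ya_ky+yv_ky$ and $ya_ky-\frac34\leq yw_ky$, so
\begin{equation}
[u_m]\leq[(y^2-\tfrac78)_+]\leq[w_k]+[(yv_ky-\tfrac18)_+].
\end{equation}
For large $k$ and any lower semicontinuous trace with $d_\tau(w_k)<\infty$, \eqref{eq:nu} now gives
\begin{equation}
d_\tau(u_m)\leq\big(1+8K\nu_{I,m+1}(v_k)\big)d_\tau(w_k)\leq2d_\tau(w_k).
\end{equation}
Theorem~\ref{thm:comparison}, applied with $d+1$ copies of $w_k\oplus w_k\oplus w_k$, yields \eqref{eq:uniform}.
\end{proof}

\begin{prop}\label{prop:square-zero}
There are square-zero contractions $n_1,\dots,n_r\in F$ such that, with $a=2(d+1)\sum_i(n_i^*n_i+n_in_i^*)$, the element $(a-\frac12)_+$ is large.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:cover} with finite sets $\cG_j$ increasing to a dense subset of $B$ and with $\delta=1/j$. At stage $j$, choose $k$ so large that $\nu_{I,m}(v_k)<1/j$ and \eqref{eq:uniform} hold for the first $j$ pairs $(I,m)$. This gives square-zero contractions $n_i\in F$, a positive lift $(a_j)$ of $a$, and elements $v_j'\in B_+$ such that $a_j+v_j'\geq1$ and, for each $(I,m)$, we have $\nu_{I,m}(v_j')\to0$ and $a_j$ eventually satisfies \eqref{eq:uniform}. The $v_j'$ are uniformly bounded by their construction.

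Let $e=(1-a)_+\in F$ and $v'=(v_j')_j$, so that $e^3\leq ev'e$. With $e'=u_{m+1}eu_{m+1}$, we have $u_me^3u_m\leq e'(u_mv'u_m)e'$. So every limit trace vanishes on $e^3$, and $e\in\cN$. Hence $(a-\frac12)_+$ is invertible modulo $\cN$.

Fix $(I,m)$ and $\delta>0$, and put $x=u_{m+5}$. By \eqref{eq:uniform}, for large $j$ we can write $(u_m-\delta)_+$ as a sum of $3(d+1)$ elements $z^*z$ with $zz^*\in\her((xa_jx-\frac34)_+)$. These $z$ are contractions. They satisfy $g(xa_jx)z=z$, where $g$ is continuous, $0$ on $[0,\frac12]$, and $1$ on $[\frac34,\infty)$. So $u_m$ lies in the ideal of $B_\infty$ generated by $(xax-\frac12)_+\leq(a-\frac12)_+x^2$.
\end{proof}

The following estimate is the device used in \cite{OAI26} to split tensor powers of character-free algebras. We need to apply it to algebras that do have characters, so we state it separately and include a proof, following the method of \cite{OAI26}.

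\begin{lem}[{cf.\ \cite{OAI26}}]\label{lem:sign}
For every $\delta>0$, there are $m\in\bN$ and a function $P\colon(\bR^r)^m\to\bR$, affine in each of its $m$ variables, with the following property. Whenever $\xi_j^0,\xi_j^1\in[-1,1]^r$ satisfy $\|\xi_j^0-\xi_j^1\|\geq\delta$ for $j=1,\dots,m$, the numbers $P(\xi_1^{\sigma_1},\dots,\xi_m^{\sigma_m})$, $\sigma\in\{0,1\}^m$, include a positive one and a negative one.
\end{lem}

\begin{proof}
Let $\zeta_j^i\in\bR^{r+1}$ be the normalization of $(1,\xi_j^i)$. By compactness, there is $\rho\in(0,1)$, depending only on $r$ and $\delta$, with $|\langle\zeta_j^0,\zeta_j^1\rangle|\leq\rho$. Call any family of unit vectors with this property admissible. Let $g$ be a standard Gaussian vector in $(\bR^{r+1})^{\otimes m}$, and put $X_\sigma=\langle g,\zeta_1^{\sigma_1}\otimes\dots\otimes\zeta_m^{\sigma_m}\rangle$.

A Hamming ball of radius $m/4$ contains at most a proportion $e^{-m/8}$ of $\{0,1\}^m$. So there are $N=\lfloor\min\{e^{m/8},\rho^{-m/4}/100\}\rfloor$ points $\sigma$ at mutual distance at least $m/4$. For a fixed admissible family, the covariance matrix of the corresponding $X_\sigma$ is within $1/100$ of the identity in norm. Their joint density is therefore at most $(101/99)^{N/2}$ times that of $N$ independent centered Gaussians of variance $1.01$. So the probability that they are all at most $1$ is at most $0.9^N$, and the same holds for the probability that they are all at least $-1$.

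Set $\epsilon=(4m(r+1)^{m/2})^{-1}$. The admissible families contain an $\epsilon$-net, for the maximum of the distances between corresponding vectors, of size at most $(3/\epsilon)^{2m(r+1)}=e^{O(m^2)}$. Also, $\|g\|\leq2(r+1)^{m/2}$ with probability at least $3/4$. Since $N$ grows exponentially in $m$, for large $m$ there is a $g$ satisfying this bound such that $\max_\sigma X_\sigma>1$ and $\min_\sigma X_\sigma<-1$ throughout the net. Moving each vector by $\epsilon$ changes $X_\sigma$ by at most $m\epsilon\|g\|\leq1/2$. So $P(\xi_1,\dots,\xi_m)=\langle g,(1,\xi_1)\otimes\dots\otimes(1,\xi_m)\rangle$ works.
\end{proof}

By a \emph{copy} of a subset of $F$, we mean its image under $\eta^*$ for a strictly increasing $\eta$. These endomorphisms preserve $F$, $\cN$, and largeness. Every separable subset of $F$ has a copy commuting with any given separable subset of $B_\infty$.

We will use two observations. First, if a large element lies in the ideal of $F$ generated by $f\in F_+$, then $f$ is large. Second, suppose $f$ is large, and choose a separable subalgebra $S\subseteq B_\infty$ containing $B$, $f$, and countably many elements witnessing this. If $f'$ is large and commutes with $S$, then $ff'$ is large. Indeed, $f'I$ lies in the ideal generated by $ff'I$, and $f'$ lies in the ideal of $F$ generated by $ff'$ and $\cN$.

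\begin{prop}\label{prop:orthogonal}
There is an infinite sequence of pairwise orthogonal large elements.
\end{prop}

\begin{proof}
Let $n_i$ and $a$ be as in Proposition~\ref{prop:square-zero}. Put $x_i=n_i+n_i^*$, so that $a=2(d+1)\sum_ix_i^2$, and let $D=C^*(1,n_1,\dots,n_r)$. Set $\delta=(4(d+1)r)^{-1/2}$. In any quotient of $D$ in which $(a-\frac12)_+$ is non-zero, some $x_i$ has norm at least $\delta$. Its spectrum is symmetric, since $n_i^2=0$. So this quotient has two states whose values on $x=(x_1,\dots,x_r)$ are at distance at least $\delta$.

Take $m$ and $P$ from Lemma~\ref{lem:sign}. By the second observation, we can choose commuting copies $D_1,\dots,D_m$ of $D$ so that the product $b$ of the $m$ copies of $(a-\frac12)_+$ is large. Let $X$ be the self-adjoint element obtained by evaluating $P$ on the $m$ copies of $x$.

Let $\pi$ be an irreducible representation of $C^*(D_1,\dots,D_m)$ with $\pi(b)\neq0$. The $\pi(D_j)$ generate commuting factors, so the image of $\pi$ is a $C^*$-completion of their algebraic tensor product. By minimality of the spatial norm, every product state extends to it. Lemma~\ref{lem:sign} gives product states on which $\pi(X)$ takes both signs. Thus $\pi(X_+)\neq0\neq\pi(X_-)$. It follows that $b$ lies in the ideal generated by $X_+$ and in that generated by $X_-$, so both are large.

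Finally, choose successive commuting copies $X^{(1)},X^{(2)},\dots$ of $X$ as in the second observation. The elements $X_-^{(1)}\cdots X_-^{(j-1)}X_+^{(j)}$, $j\in\bN$, are orthogonal and large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
It suffices to construct $\kappa$, since we can then take a copy of the sequence in Proposition~\ref{prop:orthogonal} which commutes with $\kappa(\cC)$. If $\cN=F$, let $\kappa$ be evaluation at $0$. So assume $\cN\neq F$.

Let $n_1,\dots,n_r$ be as in Proposition~\ref{prop:square-zero}. Choose orthogonal large contractions $g_1,\dots,g_r$ which, together with elements witnessing their fullness modulo $\cN$, commute with all the $n_i$. Then $n=\sum_ig_in_i$ is a square-zero contraction, and $n^*n+nn^*=\sum_ig_i^2(n_i^*n_i+n_in_i^*)$ is full modulo $\cN$. So there is a cpc order zero map $\rho\colon M_2\to F$ with $\rho(1)=|n|+|n^*|$ full modulo $\cN$. Choose finitely many $c_l\in F$ with $1-\sum_lc_l^*\rho(1)c_l\in\cN$, and let $C=1+\|\sum_lc_lc_l^*\|$.

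Take commuting copies of $C^*(\rho(M_2),\{c_l\}_l)$, and let $\rho_1,\rho_2,\dots$ be the corresponding copies of $\rho$. If $b\in F_+$ commutes with the $j$th copy, then $\tau(b)\leq C\tau(b\rho_j(1))$ for every limit trace $\tau$. Hence the elements $e_j=\prod_{i\leq j}(1-\rho_i(1))$, with $e_0=1$, satisfy
\begin{equation}
\tau(e_j)\leq(1-1/C)^j.
\end{equation}
The cpc order zero maps $e_{i-1}\rho_i$, $1\leq i\leq j$, have commuting ranges, and their values at $1$ add to $1-e_j$. By \cite[Lemma~7.6]{KR14}, there is a single cpc order zero map $M_2\to F$ taking $1$ to $1-e_j$. Letting $j\to\infty$, a diagonal argument gives a unital $^*$-homomorphism $M_2\to F/\cN$. Taking commuting copies, we obtain a unital embedding of $M_{2^\infty}$, and hence of $\cZ$, into $F/\cN$.

Let $S\subseteq F$ be a separable unital subalgebra mapping onto this copy of $\cZ$. A quasicentral approximate unit and a diagonal argument give a positive contraction $v\in\cN\cap S'$ which acts as a unit on $S\cap\cN$. The $^*$-homomorphism $C_0(0,1]\otimes S\to F$ given by $g\otimes x\mapsto g(1-v)x$ vanishes on $C_0(0,1]\otimes(S\cap\cN)$. So it descends to the cone over $\cZ$, and we let $\kappa$ be its unitization. For $g\in C[0,1]$ with $g(1)=0$, we have $\kappa(g)=g(1-v)\in\cN$.
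\end{proof}

We end this section by recording how $\cN$ will be used. Let $E$ be $B\otimes\cK$ or $B\otimes\cK\otimes\cZ$. We regard $B$ as a corner of $E$, and we let $F$ act on $E_\infty$ by multipliers commuting with $E$.

\begin{lem}\label{lem:small}
Let $e\in\cN_+$ and $I\in\cI$, and let $y$ be a positive element in the ideal of $E$ generated by $I$. Let $w_0,\dots,w_d\in E_\infty$ be pairwise orthogonal positive elements, each generating an ideal that contains $I$, and put $w=\sum_jw_j$. Then for every $\delta>0$, there is $z\in\overline{wE_\infty}$ with $\|z^*z-ey\|\leq3\delta$.
\end{lem}

\begin{proof}
We may assume $e$ is a contraction. Lift $e$ to positive contractions $e_k$, and lift the $w_j$ to orthogonal positive elements $w_{j,k}$. Choose $m$ and finitely many $c_i\in E$ with $\|y-\sum_ic_i^*u_m^2c_i\|<\delta$. Put $b_k=\sum_ic_i^*u_me_ku_mc_i$, so that $(b_k)_k$ is within $\delta$ of $ey$.

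Since $u_{m+2}$ lies in the ideal generated by each $w_j$, there are $K\in\bN$ and $\gamma>0$ with $[u_{m+1}]\leq K[(w_{j,k}-\gamma)_+]$ for all $j$ and all large $k$. By \eqref{eq:nu}, for large $k$ and every lower semicontinuous trace $\tau$ on $E$ with $d_\tau((w_{j,k}-\gamma)_+)<\infty$,
\begin{equation}
d_\tau((b_k-\delta)_+)\leq\delta^{-1}\tau(b_k)\leq\delta^{-1}K\sum_i\|c_i\|^2\,\nu_{I,m}(e_k)\,d_\tau((w_{j,k}-\gamma)_+).
\end{equation}
As $\nu_{I,m}(e_k)\to0$, Theorem~\ref{thm:comparison} applies for large $k$. It gives $z_k\in E$ with $z_k^*z_k=(b_k-2\delta)_+$ and $z_kz_k^*\in\her((\sum_jw_{j,k}-\gamma)_+)$. Then $z=(z_k)_k$ satisfies $g(w)z=z$ for any continuous $g$ with $g(0)=0$ and $g=1$ on $[\gamma,\infty)$.
\end{proof}

\section{Excision relative to the ideals of the codomain}\label{sec:excision}

Matui and Sato reduce comparison in a relative commutant to comparison of positive elements by excising pure states (\cite{MS12}). We need a version of this for an arbitrary subalgebra of a nuclear $C^*$-algebra, with no fullness hypothesis. The proof combines excision with a Hahn--Banach argument in the style of Kirchberg and R{\o}rdam (\cite{KR05}).

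Write $A^+$ for $A$ with a new unit adjoined. Given a finite set $\cF\subseteq A$ of self-adjoint elements and $\epsilon>0$, an \emph{$(\cF,\epsilon)$-tile} consists of a ucp map $\alpha\colon A^+\to M_k$, elements $a_1,\dots,a_k\in A$, and non-zero positive contractions $p,x,y\in A$ with $px=x$ and $xy=y$, such that
\begin{equation}\label{eq:tile}
\big\|\big(pa_i^*aa_jp-\alpha(a)_{ij}p^2\big)_{i,j}\big\|_{M_k(A)}<\epsilon,\qquad a\in\cF\cup\{1\}.
\end{equation}

\begin{lem}\label{lem:tiles}
Let $A$ be a $C^*$-subalgebra of a nuclear $C^*$-algebra $E$. Let $\cF$ and $\epsilon$ be as above, and let $c\in A$ be a positive contraction. There are finitely many $(\cF,\epsilon)$-tiles $(\alpha_l,(a_{l,i})_i,p_l,x_l,y_l)$ and elements $b_{l,i}\in E$ with
\begin{equation}\label{eq:tiling}
\Big\|cac-\sum_l\sum_{i,j}\alpha_l(a)_{ij}\,b_{l,i}^*y_lb_{l,j}\Big\|<\epsilon,\qquad a\in\cF\cup\{1\}.
\end{equation}
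\end{lem}

\begin{proof}
Below, $a$ ranges over $\cF\cup\{1\}$. The tuples of sums appearing in \eqref{eq:tiling} form a convex cone. If its closure does not contain $(cac)_a$, there are self-adjoint functionals $\omega_a\in E^*$ such that $\sum_a\omega_a(cac)<0$, while
\begin{equation}\label{eq:separate}
\sum_a\sum_{i,j}\alpha(a)_{ij}\,\omega_a(b_i^*yb_j)\geq0
\end{equation}
for every tile and all $b_i\in E$. Let $(\pi,\xi)$ be the GNS construction for $\sum_a|\omega_a|$. Write $\omega_a=\langle\pi(\,\cdot\,)t_a\xi,\xi\rangle$ with $t_a\in\pi(E)'$ self-adjoint. As $\xi$ is cyclic, \eqref{eq:separate} says that
\begin{equation}\label{eq:positive}
\sum_a\alpha(a)\otimes\pi(y)t_a\geq0
\end{equation}
for every tile. On the other hand, $\sum_a\pi(cac)t_a$ is not positive.

Let $C$ be the unital $C^*$-algebra generated by the $t_a$. Choose an irreducible representation of $\overline{\operatorname{span}}\,\pi(E)C$ in which the last element is not positive, and use bars for images in this representation. The algebras $\bar E$ and $\bar C$ generate commuting factors, and $\bar E$ is nuclear, so the image is $\bar E\otimes\bar C$. Hence $\sum_a\bar c\bar a\bar c\otimes\bar t_a$ is not positive in $\bar A\otimes\bar C$. So there are an irreducible representation $\sigma$ of $A$ factoring through $\bar A$, and a compression $\alpha\colon A^+\to M_k$ of $\sigma$ to a finite-dimensional subspace, such that $\sum_a\alpha(a)\otimes\bar t_a$ is not positive.

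Fix a unit vector $\zeta\in H_\sigma$, with associated pure state $\omega$. By Kadison's transitivity theorem, there are $a_i\in A$ such that the vectors $\sigma(a_i)\zeta$ form the chosen orthonormal basis of this subspace. Then $\alpha(a)_{ij}=\omega(a_i^*aa_j)$. By \cite[Proposition~2.2]{AAP86}, $\omega$ is excised by a net of positive contractions $h\in A$ with $\omega(h)=1$. Taking $p,x,y$ to be suitable functions of such an $h$, we obtain a tile with $\omega(y)=1$. In particular, $\bar y\neq0$. By \eqref{eq:positive}, $\sum_a\alpha(a)\otimes\bar y\otimes\bar t_a\geq0$. This forces $\sum_a\alpha(a)\otimes\bar t_a\geq0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

We will first prove an existence and uniqueness theorem in the sequence algebra.

\begin{thm}\label{thm:sequence}
Let $A$ and $B$ be separable, with $B$ unital and $\ndim{B}\leq d<\infty$. Let $\theta\colon A\to B\otimes\cK\otimes\cZ$ be essential. Then there is a $^*$-homomorphism $\Phi\colon A\to(B\otimes\cK)_\infty$ with $\Phi\otimes1_\cZ\sim\theta$ in $(B\otimes\cK\otimes\cZ)_\infty$, and any two such maps $\Phi,\Phi'$ satisfy $\Phi\sim\Phi'$.
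\end{thm}

The map $\Phi$ will be a complement in the following sense. Let $\Psi,\Xi\colon A\to D$ be $^*$-homomorphisms into a unital $C^*$-algebra. An \emph{embedding} of $\Psi$ in $\Xi$ is an element $U\in D$ with
\begin{equation}
U\Psi(a)=\Xi(a)U\quad\text{and}\quad U^*U\Psi(a)=\Psi(a),\qquad a\in A.
\end{equation}
Then $UU^*$ commutes with $\Xi(A)$ and is a projection modulo the annihilator of $\Xi(A)$. The \emph{complement} of $U$ is the $^*$-homomorphism
\begin{equation}
\Xi_U=\Xi-U\Psi(\,\cdot\,)U^*=(1-UU^*)\Xi.
\end{equation}

\begin{lem}\label{lem:homotopy}
If $(U_s)_{s\in[0,1]}$ is a norm-continuous path of embeddings of $\Psi$ in $\Xi$, then $\Xi_{U_0}\sim\Xi_{U_1}$.
\end{lem}

\begin{proof}
The elements $1-U_sU_s^*$ give a continuous path of projections in the quotient of $D\cap\Xi(A)'$ by the annihilator of $\Xi(A)$. So the endpoints are Murray--von Neumann equivalent there. A contractive lift of the partial isometry implements $\Xi_{U_0}\sim\Xi_{U_1}$.
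\end{proof}

We now fix the data used in the proof of Theorem~\ref{thm:sequence}. Put $E=B\otimes\cK\otimes\cZ$. Every $\Phi$ as in the theorem has the same kernel as $\theta$, so we may assume that $\theta$ is an inclusion $A\subseteq E$.

Choose finite sets $\cF$ increasing to a dense set of self-adjoint elements of $A$, tolerances $\epsilon\to0$, and an approximate unit of positive contractions $c\in A$. Apply Lemma~\ref{lem:tiles} to each triple $(\cF,\epsilon,c)$ in this sequence. Let $\cI$ consist of the ideals $I_\theta(y)$, where $y$ comes from one of the countably many resulting tiles. These ideals are thick by Lemma~\ref{lem:thick}. Let $\kappa$ and $(f_j)$ be given by Theorem~\ref{thm:central}.

Next, let $S\subseteq E_\infty$ be any separable $C^*$-subalgebra containing $E$. Recall that $\cZ$ is the closure of an increasing union of prime dimension drop algebras (\cite{JS99}), each of which has unital representations in all sufficiently large dimensions. By Arveson's theorem, there are almost multiplicative ucp maps $\cZ\to M_N$ for all large $N$. Moreover, any two sufficiently multiplicative ucp maps from $\cZ$ to a unital $\cZ$-stable algebra are close, on a given finite set, after conjugating by a unitary. Indeed, the approximately inner flip of $\cZ$ conjugates each of them approximately to an almost central copy of $\cZ$; see \cite[Corollary~1.12]{TW07}.

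Let $\iota\in M_{N+1}$ be the projection onto the last $N$ coordinates. By the above, we can choose integers $N_n\geq2$, ucp maps
\begin{equation}
\lambda_n\colon\cZ\to M_{N_n}=\iota M_{N_n+1}\iota\quad\text{and}\quad\mu_n\colon\cZ\to M_{N_n+1},
\end{equation}
and unitaries $W_n\in M_{N_n+1}\otimes\cZ$, with the following two properties. The maps $\lambda$ and $\mu$ obtained by applying $\id_{B\otimes\cK}\otimes\lambda_n$ and $\id_{B\otimes\cK}\otimes\mu_n$ coordinatewise are $^*$-homomorphisms on $S$. With $W=(W_n)_n$, they satisfy
\begin{equation}\label{eq:difference}
W(\mu(x)\otimes1_\cZ)W^*=x\oplus(\lambda(x)\otimes1_\cZ),\qquad x\in S.
\end{equation}
For this, approximate the $n$th coordinates of the first $n$ members of a dense sequence in $S$ by finite sums of elementary tensors, and make the choices accurate enough on the elements of $\cZ$ that occur. The partial isometry $V=W^*\iota$ satisfies
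\begin{equation}\label{eq:V}
V^*V=\iota\quad\text{and}\quad V\lambda(x)=\mu(x)V,\qquad x\in S.
\end{equation}
Set $\Psi=\lambda|_A$ and $\Xi=\mu|_A$.

Let $R_n=B\otimes\cK^+\otimes M_{N_n+1}$. For $D\in\{\bC,\cZ\}$, define
\begin{equation}
\cM_D=\frac{\prod_nR_n\otimes D\otimes\cC}{\bigoplus_nR_n\otimes D\otimes\cC}\quad\text{and}\quad\cQ_D=\frac{\prod_n(R_n\otimes D)_\infty}{\bigoplus_n(R_n\otimes D)_\infty}.
\end{equation}
We regard $\cM_\bC\subseteq\cM_\cZ$ and $\cQ_\bC\subseteq\cQ_\cZ$, and we view $\Psi$ and $\Xi$ as maps into $\cM_\bC$. The maps $b\otimes g\mapsto b\kappa(g)$ give unital $^*$-homomorphisms $R_n\otimes D\otimes\cC\to(R_n\otimes D)_\infty$, whose ranges commute with all the $f_j$. These induce a $^*$-homomorphism $\cM_D\to\cQ_D$, which we suppress from the notation.

Call a positive contraction $T\in\cM_D\cap\Xi(A)'$ \emph{ample} if, for every $a\in A_+$ and every lift $(w_n)$ of $T\Xi(a)$,
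\begin{equation}\label{eq:ample}
\liminf_{n\to\infty}\ \inf_{s,P}\big(\|w_n(s)+P\|-\|a+P\|\big)\geq0.
\end{equation}
Here $s\in[0,1]$ is the cone variable and $P$ runs over the ideals of $B$. The next lemma is our form of property (SI).

\begin{lem}\label{lem:absorb}
Let $e\in C[0,1]$ be a positive contraction with $\kappa(e)\in\cN$, and let $J\subseteq\bN$ be infinite. Let $T\in\cM_D$ be ample, and suppose $Y\in\cM_D$ satisfies $YT\Xi(A)=0$. Then there is $t\in\cQ_D$ with
\begin{equation}\label{eq:absorb}
t\Psi(a)=\Xi(a)t,\quad t^*t\Psi(a)=e\Psi(a),\quad\text{and}\quad Yt=0,\qquad a\in A,
\end{equation}
such that $t$ has a lift whose coordinates lie in the closed right ideals generated by $\{f_j:j\in J\}$.
\end{lem}

\begin{proof}
Take one of the fixed triples $(\cF,\epsilon,c)$, with $\epsilon\leq1$, together with its tiles and elements $b_{l,i}$. Choose disjoint sets $J_l\subseteq J$ of size $d+1$, one for each tile.

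Fix $l$ and put $I=I_\theta(y_l)$. Let $(w_n)$ be a positive lift of $w=T\Xi(x_l)$ with $w_n\in B\otimes\cK\otimes M_{N_n+1}\otimes D\otimes\cC$. If $P$ is an ideal of $B$ not containing $I$, then $\|x_l+P\|=1$, because $x_ly_l=y_l$. So by \eqref{eq:ample}, for large $n$, the ideal generated by $(w_n-\frac12)_+$ contains $I$. Since $f_j$ commutes with the image of $R_n\otimes D\otimes\cC$, the ideal generated by $f_j(w_n-\frac12)_+$ contains $f_jI$. As $f_j$ is large, it contains $I$.

The $n$th coordinate $(\id\otimes\lambda_n)(y_l)$ of $\Psi(y_l)$ lies in the ideal generated by $I$. Apply Lemma~\ref{lem:small} in this coordinate, with $\delta=1/n$ and the orthogonal elements $f_j(w_n-\frac12)_+$, $j\in J_l$. We obtain $z_l\in\cQ_D$ with
\begin{equation}
z_l^*z_l=e\Psi(y_l)\quad\text{and}\quad z_l\in\overline{w\cQ_D},
\end{equation}
whose coordinates lie in the closed right ideals generated by $\{f_j:j\in J_l\}$. It follows that $\Xi(p_l)z_l=z_l$, that $Y\Xi(A)z_l=0$, and that $z_l^*\Xi(A)z_{l'}=0$ for $l\neq l'$.

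Define $t'=\sum_{l,i}\Xi(a_{l,i})z_l\lambda(b_{l,i})$, and extend $\Xi$ unitally to $A^+$. For $a\in\cF\cup\{1\}$,
\begin{equation}
t'^*\Xi(a)t'=\sum_l\sum_{i,j}\lambda(b_{l,i})^*z_l^*\,\Xi(p_la_{l,i}^*aa_{l,j}p_l)\,z_l\lambda(b_{l,j}).
\end{equation}
By \eqref{eq:tile}, this differs from
\begin{equation}
e\,\lambda\Big(\sum_l\sum_{i,j}\alpha_l(a)_{ij}\,b_{l,i}^*y_lb_{l,j}\Big)
\end{equation}
by at most $\epsilon\|\sum_{l,i}b_{l,i}^*y_lb_{l,i}\|$, which is at most $2\epsilon$ by \eqref{eq:tiling} for $a=1$. Using \eqref{eq:tiling} again,
\begin{equation}
\|t'^*\Xi(a)t'-e\Psi(cac)\|\leq3\epsilon,\qquad a\in\cF\cup\{1\}.
\end{equation}
In particular $\|t'\|\leq2$, and also $Yt'=0$.

A diagonal argument over the triples $(\cF,\epsilon,c)$ gives $t\in\cQ_D$, with coordinates in the required right ideals, such that $Yt=0$ and $t^*\Xi(a)t=t^*t\Psi(a)=e\Psi(a)$ for all $a\in A$. Expanding $(\Xi(a)t-t\Psi(a))^*(\Xi(a)t-t\Psi(a))$ shows that it vanishes.
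\end{proof}

From now on, fix positive contractions $e,\chi\in C[0,1]$ with
\begin{equation}
e|_{[0,1/2]}=1,\quad e(1)=0,\quad\chi(0)=0,\quad\text{and}\quad\chi|_{[1/2,1]}=1.
\end{equation}
Then $\kappa(e)\in\cN$. Placing the $\cZ$-leg of $V$ in the cone, we obtain elements
\begin{equation}
V_0=(1-e)^{1/2}V\quad\text{and}\quad T_0=1-\chi VV^*
\end{equation}
of $\cM_\bC$. They satisfy $V_0\Psi(a)=\Xi(a)V_0$, $V_0^*V_0=(1-e)\iota$, and $V_0^*T_0=0$. By \eqref{eq:difference}, for $a\in A_+$, we have
\begin{equation}
T_0\Xi(a)\geq(1-VV^*)\Xi(a)=W^*(a\oplus0)W
\end{equation}
after including $\cC$ in $C([0,1],\cZ)$. So $T_0$ is ample.

Apply Lemma~\ref{lem:absorb} with $D=\bC$, $T=T_0$, $Y=V_0^*$, and $J$ the odd numbers, and call the result $t_0$. Then $V_0+t_0$ is an embedding of $\Psi$ in $\Xi$. Let
\begin{equation}
\Phi_0\colon A\to\cQ_\bC
\end{equation}
be its complement. The following lemma allows us to recognize $\Phi_0$.

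\begin{lem}\label{lem:recognize}
Let $U\in\cM_D$ be a contractive embedding of $\Psi$ in $\Xi$ such that $1-UU^*$ is ample and
\begin{equation}\label{eq:standard}
U(1-e)^{1/2}\Psi(a)=V_0\Psi(a),\qquad a\in A.
\end{equation}
Then $\Xi_U\sim\Phi_0$ in $\cQ_D$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:absorb} with $T=1-UU^*$, $Y=U^*$, and $J$ the even numbers to obtain $t\in\cQ_D$. Since $U^*t=0$, the elements
\begin{equation}
U(1-se)^{1/2}+s^{1/2}t,\qquad s\in[0,1],
\end{equation}
form a path of embeddings of $\Psi$ in $\Xi$, starting at $U$. By \eqref{eq:standard}, the endpoint has the same complement as $V_0+t$, and $V_0^*t$ annihilates $\Psi(A)$. Also, $V_0^*t_0=0$, and $t_0^*t=0$ because the $f_j$ are orthogonal. So
\begin{equation}
V_0+(1-s)^{1/2}t+s^{1/2}t_0,\qquad s\in[0,1],
\end{equation}
is a path of embeddings from $V_0+t$ to $V_0+t_0$. Apply Lemma~\ref{lem:homotopy} to both paths.
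\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequence}]
We start with two remarks. First, suppose $U\in\cM_D$ is a contractive embedding and $\Xi_U\sim\theta$ in $\cM_\cZ$, where $\theta$ is placed in the first diagonal corner. Then $1-UU^*$ is ample, since equivalent maps into a sequence algebra have asymptotically equal norms, uniformly over all quotients of the coordinate algebras.

Second, we can always return from $\cQ_D$ to a single sequence algebra by choosing, for each $n$, a sufficiently late coordinate in $(R_n\otimes D)_\infty$. More precisely, given a separable subalgebra of $\cQ_\cZ$, this produces a $^*$-homomorphism from it to $\prod(R_n\otimes\cZ)/\bigoplus(R_n\otimes\cZ)$. It fixes the elements that already lie in the latter algebra, and it sends elements of $\cQ_\bC$ into $\prod R_n/\bigoplus R_n$. The maps we consider take values in the ideals given by $B\otimes\cK\otimes M_{N_n+1}\otimes D$. Identifying $\cK\otimes M_{N_n+1}$ with $\cK$ turns the first diagonal corner embedding into conjugation by an isometry, so it does not affect equivalence classes. It therefore suffices to prove both statements in the algebras $\cQ_D$.

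\emph{Existence.} Take $S=E$. Let $V'\in\cM_\cZ$ be $V$ with its $\cZ$-leg placed in the factor $D=\cZ$. By \eqref{eq:V} and \eqref{eq:difference}, $V'$ is an embedding of $\Psi$ in $\Xi$ with complement unitarily equivalent to $\theta$. The flip on $\cZ\otimes\cZ$ is approximately inner and the unitary group of $\cZ\otimes\cZ$ is connected. So there are unitaries $G_n\in\cZ\otimes\cC$ with $G_n(0)=1$ which, for $s\in[1/2,1]$, conjugate the matrix $W_n$ in the first leg to within $1/n$ of $W_n$ in the second leg.

The unitary $G=(G_n)_n\in\cM_\cZ$ commutes with $\Psi(A)$ and $\Xi(A)$. Hence $U=GV'G^*$ is an embedding with $\Xi_U\sim\theta$, and $U(1-e)^{1/2}=V_0$. By Lemma~\ref{lem:recognize}, $\Phi_0\sim\theta$ in $\cQ_\cZ$.

\emph{Uniqueness.} Let $\Phi,\Phi'\colon A\to(B\otimes\cK)_\infty$ satisfy $\Phi\otimes1\sim\theta\sim\Phi'\otimes1$. Choose $S$ to contain $\Phi(A)\otimes1$, $\Phi'(A)\otimes1$, and contractions implementing the two equivalences. It suffices to show that $\Phi\sim\Phi_0$ in $\cQ_\bC$, as the same argument applies to $\Phi'$.

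Let $u\in S$ be a contraction with $u(\Phi(a)\otimes1)u^*=a$ and $u^*au=\Phi(a)\otimes1$. Note that $\lambda(\Phi(a)\otimes1)=\Phi(a)\otimes\iota$ and $\mu(\Phi(a)\otimes1)=\Phi(a)\otimes1$. So $\lambda(u)$ implements $\Phi\otimes\iota\sim\Psi$, and $\mu(u)$ implements $\Phi\otimes1\sim\Xi$.

The unitary group of $M_{N_n+1}\otimes\cZ$ is connected. Choose unitaries $\tilde W_n\in M_{N_n+1}\otimes\cC$ with $\tilde W_n(0)=1$ and $\tilde W_n(s)=W_n$ for $s\geq1/2$. Then $\tilde W^*\iota$ is an embedding of $\Phi\otimes\iota$ in $\Phi\otimes1$, with complement unitarily equivalent to $\Phi\otimes(1-\iota)$. Thus
\begin{equation}
U=\mu(u)\,\tilde W^*\iota\,\lambda(u)^*\in\cM_\bC
\end{equation}
is a contractive embedding of $\Psi$ in $\Xi$ with $\Xi_U\sim\Phi$. In particular, $1-UU^*$ is ample. By \eqref{eq:V},
\begin{equation}
U(1-e)^{1/2}\Psi(a)=\mu(u)V_0\lambda(u)^*\Psi(a)=V_0\lambda(uu^*a)=V_0\Psi(a),\qquad a\in A.
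\end{equation}
Lemma~\ref{lem:recognize} gives $\Phi\sim\Phi_0$.
\end{proof}

\begin{thm}[{Theorem~\ref{thm:B}}]\label{thm:main}
Let $A$ and $B$ be separable with $\ndim{B}<\infty$, and let $\theta\colon A\to B\otimes\cK\otimes\cZ$ be essential. Then there is a $^*$-homomorphism $\phi\colon A\to B\otimes\cK$ with $\phi\otimes1_\cZ\sim\theta$. It is essential and unique up to $\sim$. If $A$ and $B$ are unital and $\theta$ is a unital map into the corner $B\otimes\cZ$, then $\phi$ can be chosen to be a unital map into $B$.
\end{thm}

\begin{proof}
Unitization does not change the nuclear dimension (\cite{WZ10}) or the ideals $I_\theta(a)$, and $\sim$ preserves these ideals. So we may assume $B$ is unital.

Let $\Phi$ be given by Theorem~\ref{thm:sequence}. For every $\eta\colon\bN\to\bN$ tending to infinity, $(\eta^*\circ\Phi)\otimes1\sim\eta^*\circ\theta=\theta$. The uniqueness statement gives $\eta^*\circ\Phi\sim\Phi$. By Theorem~\ref{thm:intertwine}, $\Phi\sim\phi$ for some $\phi\colon A\to B\otimes\cK$. This map is essential by Lemma~\ref{lem:typeI} and unique by Theorem~\ref{thm:sequence}.

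In the unital case, apply uniqueness to the essential map $\theta|_{\bC1}$. It shows that $\phi(1)$ is Murray--von Neumann equivalent to $1_B$. Conjugating by a partial isometry makes $\phi$ a unital map into $B$.
\end{proof}

Theorem~\ref{thm:B} follows, because $\sim$ is approximate unitary equivalence in both of its cases.

\section{Proof of Theorem~\ref{thm:A} and applications}\label{sec:A}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose $\phi\colon A\to B$ is essential, and regard $B$ as a corner of $B\otimes\cK$. Every ideal of $A\otimes\cZ$ is generated by $a\otimes1$ for some $a\in A_+$. So $\phi\otimes\id_\cZ\colon A\otimes\cZ\to B\otimes\cK\otimes\cZ$ is essential by Lemma~\ref{lem:typeI}. Theorem~\ref{thm:main} gives $\psi\colon A\otimes\cZ\to B\otimes\cK$ with $\psi\otimes1_\cZ\sim\phi\otimes\id_\cZ$. Restricting to $A\otimes1$ and using uniqueness, we get $\psi(\,\cdot\otimes1)\sim\phi$.

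Let $u\in(B\otimes\cK)_\infty$ implement this equivalence, with $u^*\psi(a\otimes1)u=\phi(a)$. Then $uu^*$ acts as a unit on $\psi(A\otimes1)$, and hence on $\psi(A\otimes\cZ)$. So $u^*\psi(\,\cdot\,)u$ is a $^*$-homomorphism extending $\phi$. Its range lies in the hereditary subalgebra generated by $\phi(A)$, and therefore in $B_\infty$.

Conversely, suppose $\phi$ extends to $\psi\colon A\otimes\cZ\to B_\infty$ but is not essential. By functional calculus, there are $a\in A_+$ and an irreducible representation $\pi$ of $B$ such that $p=\pi(\phi(a))$ is a non-zero finite-rank projection. Let $\omega$ be a free ultrafilter, and let $\pi_\omega\colon B_\infty\to\mathcal B(H_\pi)_\omega$ be the induced map into the norm ultrapower. Then $z\mapsto\pi_\omega(\psi(a\otimes z))$ is a unital $^*$-homomorphism from $\cZ$ to the finite-dimensional algebra $p\mathcal B(H_\pi)_\omega p$, which is impossible.
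\end{proof}

\begin{cor}\label{cor:dim}
Let $A$ and $B$ be separable, with $A$ nuclear and $\ndim{B}<\infty$. Every essential $^*$-homomorphism $A\to B$ has nuclear dimension at most one.
\end{cor}

\begin{proof}
Composing with $B\to B_\infty$ does not change the nuclear dimension of a $^*$-homomorphism (\cite[Proposition~2.5]{TiW14}). By Theorem~\ref{thm:A}, the composition factors through $A\otimes\cZ$, which has nuclear dimension at most one by \cite{OAI26}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
For a $^*$-homomorphism $\phi\colon A\to B$ and an irreducible representation $\pi$ of $B$, the algebra $\pi(\phi(A))\cap\cK(H_\pi)$ is a subquotient of $A$ and a direct sum of elementary algebras. So it is zero, and $\phi$ is essential. Apply Theorem~\ref{thm:A} and Corollary~\ref{cor:dim}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
A non-zero unital type~I algebra has a finite-dimensional representation. So $B$ has no non-zero type~I quotient, and full maps into $B$ or $B\otimes\cZ$ are essential by Lemma~\ref{lem:typeI}. Fullness is preserved in both directions by the bijection in Theorem~\ref{thm:B}. For the last assertion of \ref{it:D1}, note that unital embeddings $\cZ\to B\otimes\cZ$ exist and are approximately unitarily equivalent (\cite[Corollary~1.12]{TW07}).

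For \ref{it:D2}, let $\phi\colon A\to B$ be full and unital, and use the setup of Section~\ref{sec:B} with $\theta=\phi\otimes1_\cZ$. Here $\cI=\{B\}$, and we may take $u_m=1$. As $B$ has no tracial states, $\cN=F$. Moreover, $\Psi=\phi\otimes\iota$ and $\Xi=\phi\otimes1$. Apply Lemma~\ref{lem:absorb} with $D=\bC$, $e=1$, $T=1-\iota$, and $Y=\iota$. Since $N_n\geq2$, this gives an embedding of $\phi\oplus\phi$ in $\phi$. After returning to a single sequence algebra, we see that $B_\infty\cap\phi(A)'$ is properly infinite; that is, $\phi$ is $\cO_\infty$-stable. As $B$ is nuclear and $\phi$ is injective, $\phi$ is nuclear and $A$ is exact. By Gabe's uniqueness theorem (\cite[Section~8]{G24}), two full unital nuclear $\cO_\infty$-stable maps from a separable exact algebra are approximately unitarily equivalent if and only if they agree in $KL_{\mathrm{nuc}}(A,B)$. This group is $KL(A,B)$, since $B$ is nuclear.
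\end{proof}

Our last application shows that essential connecting maps force regularity of an inductive limit, however quickly the dimensions of the building blocks grow.

\begin{cor}\label{cor:limits}
Let $B=\varinjlim(B_n,\phi_n)$, where each $B_n$ is separable with finite nuclear dimension and each $\phi_n\colon B_n\to B_{n+1}$ is essential. Then $B\cong B\otimes\cZ$ and $\ndim{B}\leq1$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:A}, each of the maps $B_n\to B$ extends to a $^*$-homomorphism $B_n\otimes\cZ\to B_\infty$. A diagonal argument gives a $^*$-homomorphism $B\otimes\cZ\to B_\infty$ extending the inclusion of $B$. So $B$ is $\cZ$-stable by \cite[Theorem~2.3]{TW07}. As $B$ is nuclear, $\ndim{B}\leq1$ by \cite{OAI26}.
\end{proof}

\end{document}
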